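# Strong well-posedness by common noise of McKean–Vlasov equations with coefficients Hölder in the law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider McKean–Vlasov equations on the $d$-dimensional torus whose drift and diffusion matrix are smooth in space but only $\alpha$-Hölder continuous in the measure argument. The exponent $\alpha>0$ is arbitrary and no structure is assumed, so that uniqueness fails in general. We prove that an arbitrarily small common noise, given by a Brownian vector field with Cameron–Martin space $H^s$, restores strong existence and pathwise uniqueness as soon as $\alpha s$ exceeds a dimensional constant. It also yields propagation of chaos at an algebraic rate. Without individual noise, the condition $\alpha s>1+d/2$ suffices for every initial law, whereas strong solutions may fail to exist when $\alpha(s-d/2)<1$.

The proof rests on a smoothing effect in the measure direction, obtained by an approximate integration by parts at each scale.

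## 1. Introduction

Let $\mathcal P$ be the set of probability measures on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, endowed with the $1$-Wasserstein distance $\mathbf d$. Fix $s>1+d/2$ and let $(e_j)$ be the real trigonometric orthonormal basis of $H=H^s(\mathbb T^d;\mathbb R^d)$. Independent Brownian motions $(W^j)$ then define the vector field $W(dt,x)=\sum_je_j(x)\,dW^j_t$. For $T,\varepsilon>0$ and a further independent Brownian motion $B$ in $\mathbb R^d$, we study on $[0,T]$ the equation

$$dX_t=b(t,X_t,\mu_t)\,dt+\sigma(t,X_t,\mu_t)\,dB_t+\varepsilon W(dt,X_t),\qquad X_0\sim\mu_0,\tag{1.1}$$

where $\mu_t$ is the conditional law of $X_t$ given the common noise.

This equation describes one member of a large population moving in a random environment:

$$dX^i_t=b(t,X^i_t,\mu^N_t)\,dt+\sigma(t,X^i_t,\mu^N_t)\,dB^i_t+\varepsilon W(dt,X^i_t),\qquad\mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t}.\tag{1.2}$$

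For Lipschitz coefficients, the well-posedness of (1.1) and the convergence of (1.2) are classical [27, 8, 3].

The theorems of Zvonkin [30] and Veretennikov [29] show that noise can replace Lipschitz regularity in space. Chaudru de Raynal [6] investigated whether it can do the same in the measure argument. With $\varepsilon=0$, he proved strong well-posedness for drifts $b(t,x,\int\varphi\,d\mu)$, where $\varphi$ is Hölder and $b$ is Lipschitz in its last variable. Such drifts are only Hölder for $\mathbf d$, but they remain Lipschitz for a stronger distance. A Lipschitz condition of this kind is also present in [7, 18, 23, 25].

This condition cannot simply be dropped (see [26]). Take $d=1$, $\varepsilon=0$, $\sigma=1$, $\mu_0=(1+\frac12\cos2\pi x)\,dx$ and $b=|\int\sin(2\pi x)\mu(dx)|^\alpha$ with $\alpha<1$. Then $X_0+B_t+y_t$ solves (1.1) whenever $y$ solves the Peano equation $\dot y=|\frac14e^{-2\pi^2t}\sin2\pi y|^\alpha$, $y_0=0$.

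One is thus led to let the noise act on the measure itself. For $d=1$ and a noise similar to ours, Marx [21] proved *weak* well-posedness for drifts that are irregular in $\mu$, using Girsanov's theorem. Other smoothing noises in dimension one are built in [12, 24], and applications to mean field games are given in [11, 13]. In any dimension, Cardaliaguet and Jourdain [2] obtained weak well-posedness for an additive common noise and a drift depending on the conditional mean. In their setting, they leave open strong existence, the convergence of the natural particle system with individual noise, and more general dependence on the law. We know of no pathwise uniqueness result for a general Hölder dependence on the law, even for $d=1$.

Here we prove such a result in every dimension and for every Hölder exponent. The diffusion matrix may be degenerate, and it may be as irregular in the law as the drift. The price is that the noise and the coefficients must be smooth enough in space: $s$ has to be of order $1/\alpha$. We show that this order is necessary for the noise.

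We do not solve a PDE on $\mathcal P$. In the spirit of Davie [10] and of Catellier and Gubinelli [4], we show that the time integral of the coefficients along $\mu$ depends in a Lipschitz way on perturbations of the dynamics. Several of our tools come from earlier work. Integration by parts up to a remainder is used in [15] and, on the Wasserstein space of the circle, in [22]. Lemma 4.3 is a form of Lê's stochastic sewing lemma [20]. Sewing was combined with Lasry–Lions approximation in [1], for equations in Hilbert spaces with additive noise; see also [9]. Our counterexample is a cascade in the tradition of Tsirelson [28], with a drift chosen at random as in [16].

### Organization of this paper

The assumptions and results are stated below. Section 2 contains the background and the key estimate, Theorem 2.3. Section 3 derives well-posedness and propagation of chaos from it. Section 4 reduces Theorem 2.3 to two smoothing estimates, which are proved in Section 5. Section 6 gives the counterexample. Auxiliary lemmas are proved in Appendices A and B.

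### Notations, assumptions and main results

**Notations.** We set $\gamma=s-d/2>1$. The supremum norm on $\mathbb T^d$ is $|\cdot|_0$ and the norm of $C^r(\mathbb T^d)$ is $|\cdot|_r$. Positive spatial Hölder exponents are always chosen non-integer. The $\eta$-Hölder seminorm of a function of time is $[\cdot]_\eta$. The image of $\mu$ by $\phi$ is $\phi\#\mu$.

We work on a product $\Omega^0\times\Omega^1$, as in [3]. The first factor has a filtration $(\mathcal F_t)$ satisfying the usual conditions, for which the $W^j$ are independent Brownian motions. This filtration may be larger than that of $W$. The second factor carries $X_0$ and $B$. We write $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$, and $\mathbb E^1$ for integration over $\Omega^1$.

A *solution* is a continuous adapted pair $(X,\mu)$ satisfying (1.1), such that $\mu_t(\omega^0)$ is the law of $X_t(\omega^0,\cdot)$. It is *strong* if $\mu$ is adapted to the augmented filtration of $W$. In that case $X$ is adapted to the filtration of $(X_0,B,W)$.

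We write $Z=\mathcal O(\lambda)$ if $\|Z\|_{L^p}\le C_p\lambda$ for every $p<\infty$. The letter $\Gamma$ denotes a random variable which is $\mathcal O(1)$ and may change from line to line. Constants depend only on the data in the assumptions below, on the exponents, and on the constants in the hypotheses of the statement at hand.

**Assumption (H).** The maps $(t,\mu)\mapsto b(t,\cdot,\mu)$ and $(t,\mu)\mapsto\sigma(t,\cdot,\mu)$ are Borel with values in $H^s$. There are $M>0$ and $\alpha\in(0,1)$ such that, for $f=b$ and $f=\sigma$,

$$\|f(t,\cdot,\mu)\|_{H^s}\le M,\qquad\|f(t,\cdot,\mu)-f(t,\cdot,\nu)\|_{H^s}\le M\,\mathbf d(\mu,\nu)^\alpha .$$

We combine (H) with one of the following conditions.

- **(H1) No individual noise.** $\sigma=0$, the law $\mu_0$ is arbitrary, and $\alpha s>1+d/2$.
- **(H2) General diffusion matrix.** $\mu_0$ has a positive $C^\infty$ density $\rho_0$, and $\alpha s\ge9(d+9)^2$.

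**Main results.**

**Theorem 1.1.** *Assume (H), and either (H1) or (H2). For every $\varepsilon>0$, equation (1.1) has a strong solution, and any two solutions on the same set-up are indistinguishable.*

**Theorem 1.2.** *Under the same assumptions, consider any weak solution of (1.2) with independent initial conditions of law $\mu_0$. Let $\mu$ be the solution of (1.1) driven by the same $W$. For all $p,N\ge1$ and $R\ge2$,*

$$\mathbb P\Big(\sup_{t\le T}\mathbf d(\mu^N_t,\mu_t)>R\,N^{-\alpha/(d+8)}\Big)\le C_p(\log R)^{-p}.$$

**Theorem 1.3.** *Let $\sigma=0$ and $\alpha(s-d/2)<1$. There exist $\mu_0\in\mathcal P$ and a drift $b$, independent of $x$ and satisfying (H), such that (1.1) has a weak solution, unique in law, but no strong solution.*

**Remark 1.** Suppose that every space derivative of $b$ and $\sigma$ is bounded, and that $b,\sigma$ are bounded and Hölder in $\mu$ for some Wasserstein distance, uniformly in $(t,x)$. By interpolation, (H) then holds for one $\alpha>0$ and all $s$. The conditions on $\alpha s$ are therefore met for all large $s$.

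**Remark 2.** For $\sigma=0$, the critical Hölder exponent lies between $1/(s-d/2)$ and $(1+d/2)/s$. In particular, Veretennikov's theorem on bounded measurable drifts has no analogue for these noises. We do not determine the exact exponent, and we have not optimized the constant in (H2). Unlike [6], we do not allow irregularity in $x$.

Dividing the norm of $H$ by $\varepsilon$, we assume from now on that $\varepsilon=1$. We shall use the identities $\sum_je_j\otimes e_j=qI$, for a constant $q>0$, and $\sum_j(e_j\cdot\nabla)e_j=0$.

## 2. Mathematical background and strategy of proof

### 2.1 The frozen system

A *control* is a predictable process $c=(\beta,\varsigma)$ on $\Omega^0$, where $\beta_t$ is a vector field and $\varsigma_t$ a matrix field, both bounded by $M$ in $H^s$. Under (H1) we require $\varsigma=0$. We allow $\varsigma$ to have $2d$ columns, in which case $B$ is doubled. We set $a=\varsigma\varsigma^\top$ and associate with $c$ the flow and the conditional law

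$$d\phi_t=\beta_t(\phi_t)\,dt+\varsigma_t(\phi_t)\,dB_t+W(dt,\phi_t),\quad\phi_0=\mathrm{id},\qquad\mu^c_t=\mathbb E^1[\phi_t\#\mu_0].\tag{2.1}$$

This equation has Lipschitz coefficients. Hence the solutions of (1.1) are exactly the pairs $(\phi(X_0),\mu^c)$ for which $c_t=(b,\sigma)(t,\cdot,\mu^c_t)$. Flows are lifted to $\mathbb R^d$, so that $\phi_t-\mathrm{id}$ is periodic.

**Lemma 2.1.** *For $1<r<\gamma$, $\phi$ is a flow of $C^r$ diffeomorphisms, and*

$$\sup_t\big(|\phi_t-\mathrm{id}|_r+|\phi_t^{-1}-\mathrm{id}|_r\big)=\mathcal O(1),\qquad|\phi_t-\phi_u|_r=\mathcal O(|t-u|^{1/2}).$$

*The constants depend on $\beta$ only through a deterministic bound on $\int_0^T\|\beta_t\|_H^2\,dt$.*

For a vector field $\xi$, let $\phi^*\xi=(\nabla\phi)^{-1}\,\xi\circ\phi$ be its pull-back, and let $\phi_*$ be the inverse operation. The usual product and composition estimates in Hölder spaces give, for $0<r<\gamma-1$,

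$$|\phi_t^*\xi|_r+|\phi_{t*}\xi|_r\le\Gamma|\xi|_r,\qquad|\phi_t^*\xi-\phi_u^*\xi|_r\le\Gamma\,|\phi_t-\phi_u|_{r+1}\,|\xi|_{r+1}.\tag{2.2}$$

The first bound also holds for $r=0$.

Assume now (H2), and let $k$ be the integer in $[\gamma-2,\gamma-1)$. The measure $\mu^c_t$ has density $\rho_t=\mathbb E^1[(\rho_0\circ\phi_t^{-1})\det\nabla\phi_t^{-1}]$. By Lemma 2.1 and Jensen's inequality,

$$\sup_t\big(\|\rho_t\|_{C^k}+|1/\rho_t|_0\big)=\mathcal O(1).\tag{2.3}$$

Define

$$L[\beta,a]f=\tfrac12\sum_{i,l}\partial_{il}(a^{il}f)-\operatorname{div}(\beta f),\qquad\mathcal L=L[\beta_t,a_t]+\tfrac q2\Delta,\qquad\mathcal M_jf=-\operatorname{div}(fe_j).$$

By Itô's formula, $\rho$ solves the following equation with $f=g_j=0$:

$$dy=(\mathcal Ly+f)\,dt+\sum_j(\mathcal M_jy+g_j)\,dW^j.\tag{2.4}$$

This equation is degenerate parabolic, since $a+qI-\sum_je_j\otimes e_j=a\ge0$. Moreover $\beta$, $a$ and the $\ell^2$-valued map $(e_j)$ are bounded in $C^k$. We can therefore use the Krylov–Rozovskii theorem, in the form given in [14]: for integers $2\le l\le k-2$ and $p\ge2$, if the right-hand side below is finite, then (2.4) has a unique solution with paths in $L^2(0,T;H^1)$, and

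$$\mathbb E\sup_t\|y_t\|_{H^l}^p\le C\,\mathbb E\Big(\|y_0\|_{H^l}^2+\int_0^T\Big(\|f\|_{H^l}^2+\sum_j\|g_j\|_{H^{l+1}}^2\Big)dt\Big)^{p/2}.\tag{2.5}$$

The theorem is stated there on $\mathbb R^d$. The periodic case follows on multiplying by the weight $(1+|x|^2)^{-d}$.

### 2.2 Differentiation along a measure

Let $\Pi_N$, $N\ge1$, be the Fourier multiplier with symbol $\chi(\cdot/N)$, where $\chi\in C_c^\infty$ is even and equals $1$ near $0$. For $0<r<s$,

$$|\xi-\Pi_N\xi|_0\le CN^{-r}|\xi|_r,\qquad\|\Pi_N\xi\|_{H}\le CN^{s-r}|\xi|_r.\tag{2.6}$$

Let $m$ be the even integer in $(2+d/2,\,4+d/2]$ and let $\mathbb V=H^{-m}(\mathbb T^d)$. Then $H^m\subset C^2$, the set $\mathcal P$ is compact and convex in $\mathbb V$, and

$$C^{-1}\|\mu-\nu\|_{\mathbb V}\le\mathbf d(\mu,\nu)\le C\|\mu-\nu\|_{\mathbb V}^{1/m}.\tag{2.7}$$

For the second bound, apply $\Pi_N$ to a Lipschitz test function to get $\mathbf d(\mu,\nu)\le C(N^{-1}+N^{m-1}\|\mu-\nu\|_{\mathbb V})$, and optimize in $N$.

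A map $F$ from $\mathbb V$ to a separable Hilbert space is called *regular* if it is bounded and has a bounded Lipschitz derivative $F'$. For such a map, we set

$$DF(\mu)[\xi]=F'(\mu)\big(-\operatorname{div}(\xi\mu)\big)=\frac d{d\theta}\Big|_{\theta=0}F\big((\mathrm{id}+\theta\xi)\#\mu\big).$$

For real $F$ this equals $\int\nabla F'(\mu)\cdot\xi\,d\mu$, so that $\nabla F'(\mu)$ is the Lions derivative. If $\operatorname{Lip}F$ denotes the Lipschitz constant on $(\mathcal P,\mathbf d)$, then

$$|DF(\mu)[\xi]|\le\operatorname{Lip}F\;|\xi|_0.\tag{2.8}$$

The Hölder norms of $C^\eta(\mathcal P)$ and $C^\eta(\mathbb V)$ include the supremum norm.

**Lemma 2.2.** *Let $F\in C^\eta(\mathcal P)$ be Hilbert-valued, with $0<\eta\le1$. It is the uniform limit on $\mathcal P$ of regular maps $F^n$, which can be chosen to satisfy either one of the following properties.*

*(a) The supremum and the Hölder constant of $F^n$ on $\mathcal P$ do not exceed those of $F$.*

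*(b) $\|F^n\|_{C^{\eta/m}(\mathbb V)}\le C\|F\|_{C^\eta(\mathcal P)}$.*

*The constructions preserve measurability in a parameter. The bounds on the derivatives of $F^n$ depend only on $n$ and $\sup|F|$.*

### 2.3 Averaging properties of the conditional law

Let $\mathbf b(t,\mu)=(b,\sigma\sigma^\top)(t,\cdot,\mu)$. Since $H^s$ is an algebra, $\mathbf b(t,\cdot)$ is bounded and $\alpha$-Hölder with values in $H^s$, uniformly in $t$. We set

$$\vartheta=\alpha\ \text{ under (H1)},\qquad\vartheta=\frac\alpha{2m}\ \text{ under (H2)},\qquad\kappa=\frac\vartheta8 .$$

For two controls $c,c'$, define the $H^s$-valued processes

$$K_t=\int_0^t(\beta'_u-\beta_u,\,a'_u-a_u)\,du,\qquad I_t=\int_0^t\big(\mathbf b(u,\mu^{c'}_u)-\mathbf b(u,\mu^c_u)\big)\,du.$$

**Theorem 2.3.** *Assume (H), and either (H1) or (H2). Suppose that $[K]_{1/2+\kappa}\le\lambda$ almost surely, for a constant $\lambda>0$. Then, uniformly in $c,c'$ and $\lambda$,*

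$$\sup_t\mathbf d(\mu^c_t,\mu^{c'}_t)=\mathcal O(\lambda),\qquad[I]_{1/2+2\kappa}=\mathcal O(\lambda).$$

The bound on $I$ is linear in $\lambda$ although $\mathbf b$ is only Hölder, and it gains regularity in time. For two solutions one has $I=K$, and this will force $K=0$.

Let us describe the obstacle. Integration by parts with respect to $W$ is possible only in the directions of $H=H^s$. A perturbation transported by the flow is only controlled in $C^r$ for $r<s-1-d/2$, so $1+d/2$ derivatives are missing. We therefore split a Hölder function of the measure into pieces living at scales $\delta=2^{-n}$. For each piece, we integrate by parts only in the frequencies below about $\delta^{-1/s}$. This costs a factor of about $\delta^{-(1+d/2)/s}$, while the piece has size $\delta^\alpha$. The resulting series converges when $\alpha s>1+d/2$.

## 3. Proof of the main results

The *defect* of a control is $\mathcal D^c_t=(\beta_t,a_t)-\mathbf b(t,\mu^c_t)$. It vanishes for a solution of (1.1).

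**Proposition 3.1.** *For all controls $c,c'$, and all $\delta>0$, $R\ge2$ and $p\ge1$,*

$$\mathbb P\Big(\sup_t\mathbf d(\mu^c_t,\mu^{c'}_t)>R\delta,\ \ \sup_t\|\mathcal D^{c'}_t-\mathcal D^c_t\|_{H^s}\le\delta\Big)\le C_p(\log R)^{-p}.$$

*Proof.* Let $\mathcal N_t$ be the $(\frac12+\kappa)$-Hölder seminorm of $K$ on $[0,t]$. The increment $\mathcal N_t-\mathcal N_u$ is at most the seminorm of $K$ on $[u,t]$. As $K$ is Lipschitz, $\mathcal N$ is continuous and starts from $0$.

Let $\tau_j=\inf\{t:\mathcal N_t\ge2^j\delta\}\wedge T$, and let $c^j$ be the control equal to $c'$ on $[0,\tau_j]$ and to $c$ afterwards. Theorem 2.3 applies to the pair $(c,c^j)$ with $\lambda=2^j\delta$. If $I^j$ denotes the corresponding process, then

$$G_j:=1+\frac{[I^j]_{1/2+2\kappa}}{2^j\delta}=\mathcal O(1)$$

uniformly in $j$. On $[0,\tau_j]$ we have $\mu^{c^j}=\mu^{c'}$, and therefore $K=I^j+\int_0^\cdot(\mathcal D^{c'}_u-\mathcal D^c_u)\,du$.

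Let $\mathcal A$ be the event that $\mathcal N_T\ge2^n\delta$ and that the defects differ by at most $\delta$ at all times. On $\mathcal A$, for $1\le j\le n$,

$$2^{j-1}\delta=\mathcal N_{\tau_j}-\mathcal N_{\tau_{j-1}}\le C(\tau_j-\tau_{j-1})^\kappa\,2^j\delta\,G_j.$$

At least $n/2$ of the increments $\tau_j-\tau_{j-1}$ are at most $2T/n$. For these indices, $G_j\ge n^\kappa/C$. Markov's inequality applied to $\frac1n\sum_{j=1}^nG_j^{p/\kappa}$ gives $\mathbb P(\mathcal A)\le C_pn^{-p}$.

On $\{\mathcal N_T<2^n\delta\}$ we have $\mu^{c'}=\mu^{c^n}$. By Theorem 2.3, the probability that $\sup_t\mathbf d(\mu^c_t,\mu^{c^n}_t)$ exceeds $4^n\delta$ is at most $C2^{-n}$. We conclude by taking $n=\lfloor\log_4R\rfloor$, the case $R<4$ being trivial. ∎

*Proof of Theorem 1.1.* For two solutions the defects vanish. Taking $\delta=\eta/R$ with $\eta>0$ fixed, and letting $R\to\infty$, shows that the two conditional laws coincide. The two processes $X$ then solve the same Lipschitz equation, so they coincide as well.

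For existence, define controls step by step by

$$c^n_t=(b,\sigma)\big(t,\cdot,\mu^{c^n}_{\lfloor nt\rfloor/n}\big).$$

They are adapted to $W$. By Lemma 2.1 and Kolmogorov's criterion, the $\frac13$-Hölder seminorm of $\mu^{c^n}$ is $\mathcal O(1)$. Hence $\sup_t\|\mathcal D^{c^n}_t\|_{H^s}\to0$ in probability. By Proposition 3.1, $(\mu^{c^n})$ is Cauchy in probability in $C([0,T];\mathcal P)$, and its limit $\mu$ is adapted to $W$.

The controls $c^n$ converge to $c=(b,\sigma)(\cdot,\cdot,\mu)$, boundedly and uniformly in probability. By the stability of Lipschitz equations, $\mu^{c^n}_t\to\mu^c_t$. Thus $\mu=\mu^c$, and we have a strong solution. ∎

*Proof of Theorem 1.2.* Take for $\Omega^0$ the space carrying the particle system, and let $c_t=(b,\sigma)(t,\cdot,\mu^N_t)$. We first show that

$$\mathbb P\Big(\sup_t\mathbf d(\mu^N_t,\mu^c_t)>RN^{-1/(2m)}\Big)\le C/R,\qquad R\ge1.\tag{3.1}$$

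Set $y=\mu^N-\mu^c$. By independence, $\mathbb E\|y_0\|_{\mathbb V}^2\le C/N$. Under (H1), both measures are transported by $\phi$. So $\sup_t\mathbf d(\mu^N_t,\mu^c_t)\le\Gamma\,\mathbf d(\mu^N_0,\mu_0)$, and (3.1) follows from (2.7).

Under (H2), Itô's formula gives, in $\mathbb V$,

$$dy=\mathcal Ly\,dt+\sum_j\mathcal M_jy\,dW^j-\frac1N\sum_i\operatorname{div}\big(\delta_{X^i}\,\varsigma\,dB^i\big).$$

The last martingale has quadratic variation at most $C\,dt/N$. We show in Appendix B that

$$2\langle\mathcal Ly,y\rangle_{\mathbb V}+\sum_j\|\mathcal M_jy\|_{\mathbb V}^2\le C\|y\|_{\mathbb V}^2\qquad\text{for }y\in H^{2-m},\tag{3.2}$$

a space which contains all finite measures. Hence, for $C$ large, $e^{-Ct}(\|y_t\|_{\mathbb V}^2+1/N)$ is a nonnegative supermartingale. The maximal inequality and (2.7) give (3.1).

Apply (3.1) with $\sqrt R$ in place of $R$. Outside an event of probability $CR^{-1/2}$, both $\mathbf d(\mu^N_t,\mu^c_t)$ and $\|\mathcal D^c_t\|_{H^s}$ stay below $\delta=C_0\sqrt R\,N^{-\alpha/(2m)}$. We may assume that $R$ is large. Proposition 3.1, with $\sqrt R/(2C_0)$ in place of $R$, then compares $\mu^c$ with $\mu$. Since $2m\le d+8$, the theorem follows. ∎

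## 4. Estimation of the averaged coefficients: proof of Theorem 2.3

We fix an exponent $r$ as follows:

$$(1-\alpha)s<r<\gamma-1\ \text{ under (H1)},\qquad s-d-9<r<s-d-8\ \text{ under (H2)}.$$

Under (H1), the interval is nonempty precisely because $\alpha s>1+d/2$. Under (H2), we have $\vartheta s\ge9(d+9)>9(s-r)$, and so

$$8(s-r)\le\vartheta r.\tag{4.1}$$

In both cases, $(1-\vartheta)s<r<\gamma-1$.

The smoothing effect in the measure direction is expressed by the next two propositions, which are proved in Section 5. It is important that the random variable $\Xi$ does not depend on $F$.

**Proposition 4.1.** *Let $0\le u<w\le T$ and $\tau=w-u$. Let $\beta$ be predictable with $\|\beta_t\|_H\le C\tau^{-1/2}$, and let $\psi$ be the flow of $\beta_t\,dt+W(dt,\cdot)$ started at time $u$. Let $\nu$ be an $\mathcal F_u$-measurable element of $\mathcal P$, and let $\zeta$ be an adapted vector field on $[u,w]$ such that*

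$$|\zeta_t|_r=\mathcal O(\lambda),\qquad|\zeta_t-\zeta_{t'}|_r=\mathcal O(\lambda|t-t'|^{1/2}).\tag{4.2}$$

*There exists $\Xi=\mathcal O(\lambda)$ such that, for every real regular $F$, almost surely,*

$$\big|\mathbb E_u\,DF(\psi_w\#\nu)[\psi_{w*}\zeta_w]\big|\le\|F\|_{C^\vartheta(\mathcal P)}\;\tau^{(\vartheta-1)/2}\;\Xi .$$

**Proposition 4.2.** *Assume (H2). Let $c$ be a control, and let $\xi$ be an adapted vector field satisfying (4.2) on $[0,T]$ with $r+1$ in place of $r$. For all $u<w$, there exists $\Xi=\mathcal O(\lambda)$ such that, for every real regular $F$, almost surely,*

$$\big|\mathbb E_u\,DF(\mu^c_w)[\xi_w]\big|\le\|F\|_{C^{2\vartheta}(\mathbb V)}\,(w-u)^{(\vartheta-1)/2}\;\Xi .$$

The following lemma turns such conditional bounds into bounds on time integrals.

**Lemma 4.3.** *Let $p\ge2$, and let $Y$ be a progressive Hilbert-valued process, bounded in $L^p$. Suppose that $\|\mathbb E_uY_w\|_{L^p}\le A(w-u)^{(\vartheta-1)/2}$ for all $u<w$. Then*

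$$\Big\|\int_u^tY_w\,dw\Big\|_{L^p}\le C_{p,\vartheta}\,A\,(t-u)^{(1+\vartheta)/2}.$$

We now prove Theorem 2.3. Let $F_w$ be a regular approximation of $\mathbf b(w,\cdot)$, given by Lemma 2.2(a) under (H1) and by Lemma 2.2(b) under (H2). For $\theta\in[0,1]$, consider the control

$$\beta^\theta=(1-\theta)\beta+\theta\beta',\qquad\varsigma^\theta=\big(\sqrt{1-\theta}\,\varsigma,\ \sqrt\theta\,\varsigma'\big),$$

and denote its conditional law by $\mu^\theta$. Then $(\beta^\theta,a^\theta)=(\beta,a)+\theta\dot K$, and $\theta\mapsto\mu^\theta$ joins $\mu^c$ to $\mu^{c'}$. We shall find adapted fields $\xi^\theta$ such that $Y^\theta_w=DF_w(\mu^\theta_w)[\xi^\theta_w]$ satisfies

$$F_w(\mu^{c'}_w)-F_w(\mu^c_w)=\int_0^1Y^\theta_w\,d\theta,\qquad\|\mathbb E_uY^\theta_w\|_{H^s}=\mathcal O\big(\lambda(w-u)^{(\vartheta-1)/2}\big),\tag{4.3}$$

uniformly in $\theta$ and in the approximation.

**The case (H1).** The coefficients of the flow $\phi^\theta$ are affine in $\theta$ and $C^{r+1}$ in space. Treating $\theta$ as an additional coordinate shows that $\phi^\theta_t(x)$ is $C^1$ in $(\theta,x)$ [17, Section 4.6]. Variation of constants in the linearized equation gives

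$$\partial_\theta\phi^\theta_t=\nabla\phi^\theta_t\,\zeta^\theta_t,\qquad\zeta^\theta_t=\int_0^t(\phi^\theta_u)^*\dot K_u\,du.\tag{4.4}$$

We have $H\subset C^{r+1}$. By (2.2), Lemma 2.1 and Kolmogorov's criterion, $u\mapsto(\phi^\theta_u)^*$ is $\frac{1-\kappa}2$-Hölder with values in the bounded operators from $H$ to $C^r$, with norm $\mathcal O(1)$. Since $\frac{1-\kappa}2+\frac12+\kappa>1$, Young's estimate yields

$$|\zeta^\theta_t-\zeta^\theta_{t'}|_r\le\Gamma\lambda\,|t-t'|^{1/2+\kappa}\qquad\text{for all }t,t'.$$

Set $\xi^\theta_t=\phi^\theta_{t*}\zeta^\theta_t$. The first part of (4.3) follows from (4.4), and so does the bound

$$\sup_t\mathbf d(\mu^c_t,\mu^{c'}_t)\le\int_0^1\sup_t|\xi^\theta_t|_0\,d\theta=\mathcal O(\lambda).$$

Apply Proposition 4.1 with $\psi_t=\phi^\theta_t\circ(\phi^\theta_u)^{-1}$, $\nu=\mu^\theta_u$ and $\zeta_t=\phi^\theta_{u*}\zeta^\theta_t$. Take the real functions $\langle F_w,e\rangle$, where $e$ runs over a countable dense subset of the unit sphere of $H^s$. Since $\Xi$ does not depend on $e$, we obtain the second part of (4.3).

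**The case (H2).** Let $\rho^\theta$ be the density of $\mu^\theta$, and consider (2.4) for the control with index $\theta$. Let $z^\theta$ be its solution with $z^\theta_0=0$, $f=L[\dot K]\rho^\theta$ and $g_j=0$.

The difference $\rho^{\theta'}-\rho^\theta$ solves the same equation with $f=(\theta'-\theta)L[\dot K]\rho^{\theta'}$. Applying (2.5) with $l=k-2$, and then with $l=k-4$, we get

$$\sup_t\big\|\rho^{\theta'}_t-\rho^\theta_t-(\theta'-\theta)z^\theta_t\big\|_{H^{k-4}}=\mathcal O(|\theta'-\theta|^2).$$

Thus $z^\theta=\partial_\theta\rho^\theta$.

We need to bound $z=z^\theta$ in terms of $K$ rather than $\dot K$. Write $\rho=\rho^\theta$. By the product rule, $y=z-L[K]\rho$ solves (2.4) with $y_0=0$ and with the commutators

$$f=\big[\mathcal L,L[K]\big]\rho,\qquad g_j=\big[\mathcal M_j,L[K]\big]\rho$$

as sources. Since $\sup_t\|K_t\|_{H^s}\le C\lambda$, the bound (2.3) shows that they are $\mathcal O(\lambda)$ in $H^{k-4}$ and in $\ell^2(H^{k-3})$ respectively, uniformly in time. By (2.5), and then by the equation itself,

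$$\sup_t\|y_t\|_{H^{k-4}}=\mathcal O(\lambda),\qquad\|y_t-y_{t'}\|_{H^{k-6}}=\mathcal O(\lambda|t-t'|^{1/2}).$$

The equation for $\rho$ likewise gives $\|\rho_t-\rho_{t'}\|_{H^{k-2}}=\mathcal O(|t-t'|^{1/2})$. Hence $z$ satisfies the same two bounds as $y$. Integrating in $\theta$, we obtain $\sup_t\mathbf d(\mu^c_t,\mu^{c'}_t)=\mathcal O(\lambda)$.

The function $z_t$ has mean zero, so we may set $\xi^\theta=-\nabla\Delta^{-1}z/\rho$. Then $z=-\operatorname{div}(\rho\,\xi^\theta)$, which gives the first part of (4.3), with the integral taken in $L^p$. Our choice of $r$ ensures that $H^{k-5}\subset C^{r+1}$. Together with (2.3), this shows that $\xi^\theta$ satisfies the hypothesis of Proposition 4.2. The second part of (4.3) follows as before.

**Conclusion.** For a fixed approximation, $Y^\theta$ is bounded in $L^p$. Lemma 4.3 and integration in $\theta$ give

$$\Big\|\int_u^t\big(F_w(\mu^{c'}_w)-F_w(\mu^c_w)\big)dw\Big\|_{H^s}=\mathcal O\big(\lambda(t-u)^{(1+\vartheta)/2}\big),$$

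with constants independent of the approximation. The same bound therefore holds for $I_t-I_u$. Since $\frac12+2\kappa<\frac{1+\vartheta}2$, Kolmogorov's criterion completes the proof. ∎

## 5. Differentiation and estimation along the measure: proofs of Propositions 4.1 and 4.2

Both proofs use a decomposition of $F$ into scales.

**Lemma 5.1.** *Let $F$ be real and regular, and let $0<\eta<1$. In each of the following cases, $F$ is a finite sum of regular functions $F_n$, $n\ge0$, with the stated bounds.*

*(a) If $\|F\|_{C^\eta(\mathcal P)}\le1$, then $|F_n|\le C2^{-n\eta}$ on $\mathcal P$ and $\operatorname{Lip}F_n\le C2^{n(1-\eta)}$.*

*(b) If $\|F\|_{C^\eta(\mathbb V)}\le1$, then $|F_n|\le C2^{-n\eta}$ and $\|F_n'\|\le C2^{n(1-\eta)}$ on $\mathbb V$, and $F_n'$ is $C2^{n(2-\eta)}$-Lipschitz on $\mathbb V$.*

### 5.1 Proof of Proposition 4.1

Write $\nu_w=\psi_w\#\nu$ and $\Lambda_F(\zeta)=DF(\nu_w)[\psi_{w*}\zeta]$. This expression is linear in $F$ and in $\zeta$. By (2.8),

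$$|\Lambda_F(\zeta)|\le\Gamma\operatorname{Lip}F\;|\zeta|_0.\tag{5.1}$$

In the first two steps, we assume that $\beta=0$. We fix $v\in[u,w)$ and an $\mathcal F_v$-measurable field $\zeta$ such that $|\zeta|_r$ has all moments. We set $\ell=w-v$.

**Step 1: approximate integration by parts.** Let $h$ be a bounded predictable $H$-valued process supported in $[v,w]$, and let $\psi^{\theta h}$ be the flow with drift $\theta h$. By Girsanov's theorem, the quantity

$$\mathbb E_v\Big[F(\psi^{\theta h}_w\#\nu)\exp\Big(-\theta\int_v^w\langle h_t,dW_t\rangle_H-\frac{\theta^2}2\int_v^w\|h_t\|_H^2\,dt\Big)\Big]$$

does not depend on $\theta$. We differentiate at $\theta=0$ using (4.4); the difference quotients are bounded in $L^2$. This gives Bismut's identity

$$\mathbb E_v\,\Lambda_F\Big(\int_v^w\psi_t^*h_t\,dt\Big)=\mathbb E_v\Big[F(\nu_w)\int_v^w\langle h_t,dW_t\rangle_H\Big].\tag{5.2}$$

By truncation, it extends to processes $h$ such that $\sup_t\|h_t\|_H$ has all moments.

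Choose $h_t=\ell^{-1}\Pi_N\psi_{t*}\zeta$. Then

$$\zeta-\int_v^w\psi_t^*h_t\,dt=\frac1\ell\int_v^w\psi_t^*(1-\Pi_N)\psi_{t*}\zeta\,dt.$$

By (2.2) and (2.6), this remainder has supremum norm at most $\Gamma N^{-r}|\zeta|_r$, and $\|h_t\|_H\le\Gamma\ell^{-1}N^{s-r}|\zeta|_r$. We use (5.1) for the remainder, and (5.2) with Itô's isometry for the main part. This yields

$$|\mathbb E_v\Lambda_F(\zeta)|\le\Gamma_v|\zeta|_r\,\min\Big\{\operatorname{Lip}F,\ \ \sup_{\mathcal P}|F|\,\ell^{-1/2}N^{s-r}+\operatorname{Lip}F\;N^{-r}\Big\}.\tag{5.3}$$

Here $\Gamma_v=(\mathbb E_v\Gamma^2)^{1/2}$ is $\mathcal O(1)$, and it does not depend on $F$, $N$ or $\zeta$.

**Step 2: summation over scales.** Let $\|F\|_{C^\vartheta(\mathcal P)}\le1$, and apply (5.3) to the pieces $F_n$ of Lemma 5.1(a).

When $2^n\sqrt\ell\le1$, we use the first bound in (5.3). These terms add up to at most $C\ell^{(\vartheta-1)/2}\Gamma_v|\zeta|_r$.

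When $2^n\sqrt\ell>1$, we use the second bound with $N^s=2^n\sqrt\ell$. The minimum in (5.3) is then at most

$$C\,2^{n(1-\vartheta)}N^{-r}=C\,\ell^{(\vartheta-1)/2}\,\big(2^n\sqrt\ell\big)^{1-\vartheta-r/s}.$$

Since $r>(1-\vartheta)s$, these terms form a convergent geometric series. Therefore

$$|\mathbb E_v\Lambda_F(\zeta)|\le C\,\|F\|_{C^\vartheta(\mathcal P)}\,(w-v)^{(\vartheta-1)/2}\,\Gamma_v|\zeta|_r.\tag{5.4}$$

**Step 3: the general case.** Let $\mathbb Q$ be the Girsanov measure under which $W+\int_u^\cdot\beta_t\,dt$ is Brownian up to time $w$. Let $Z_t$ be the density of $\mathbb P$ with respect to $\mathbb Q$ on $\mathcal F_t$. Since $\int_u^w\|\beta_t\|_H^2\,dt\le C$, the symbol $\mathcal O$ has the same meaning under both measures. Moreover,

$$Z_u=1,\qquad Z_t-Z_{t'}=\mathcal O\big((|t-t'|/\tau)^{1/2}\big).$$

Under $\mathbb Q$ the flow $\psi$ has no drift, so (5.4) holds for $\mathbb E^{\mathbb Q}_v$.

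Let $u_j=w-2^{-j}\tau$. Set $\Delta_0=\zeta_u$ and $\Delta_j=Z_{u_j}\zeta_{u_j}-Z_{u_{j-1}}\zeta_{u_{j-1}}$ for $j\ge1$. Then $\Delta_j$ is $\mathcal F_{u_j}$-measurable, $|\Delta_j|_r=\mathcal O(\lambda2^{-j/2})$, and $\sum_j\Delta_j=Z_w\zeta_w$. By Bayes' formula and linearity,

$$\mathbb E_u\Lambda_F(\zeta_w)=\mathbb E^{\mathbb Q}_u\Lambda_F(Z_w\zeta_w)=\sum_{j\ge0}\mathbb E^{\mathbb Q}_u\,\mathbb E^{\mathbb Q}_{u_j}\Lambda_F(\Delta_j).$$

Applying (5.4) to each term proves the proposition with

$$\Xi=C\sum_{j\ge0}2^{j(1-\vartheta)/2}\,\mathbb E^{\mathbb Q}_u\big[\Gamma_{u_j}|\Delta_j|_r\big].$$

Indeed, the $j$-th term of this series is $\mathcal O(\lambda2^{-j\vartheta/2})$. ∎

### 5.2 Proof of Proposition 4.2

The individual noise acts on the density $\rho$ of $\mu=\mu^c$ like a velocity field:

$$L[\beta,a]\rho=-\operatorname{div}(\rho V),\qquad V=\beta-\frac{\operatorname{div}(a\rho)}{2\rho}.$$

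By (2.3), $\sup_t|V_t|_r=\mathcal O(1)$. However, $V$ need not belong to $H$. At each scale, we replace it by a field in $H$ on a short time window.

Let $\|F\|_{C^{2\vartheta}(\mathbb V)}\le1$ and let $F_n$ be given by Lemma 5.1(b). Fix $n$ and set

$$\delta=2^{-n},\qquad N=\delta^{-2/r},\qquad\tau_n=\min(w-u,\delta^\vartheta),\qquad u_n=w-\tau_n.$$

On $[u_n,w]$, define

$$\bar V_t=\Pi_NV_t\;\mathbf 1\big\{\|\Pi_NV_t\|_H\le\delta^{-\vartheta/2}\big\}.$$

Then $\|\bar V_t\|_H\le\tau_n^{-1/2}$. By (2.6) and (4.1), $\|\Pi_NV_t\|_H\le C\delta^{-\vartheta/4}|V_t|_r$. So the indicator vanishes only if $|V_t|_r\ge\delta^{-\vartheta/4}/C$. Since $\sup_t|V_t|_r$ has all moments, (2.6) and Markov's inequality give

$$\sup_t|V_t-\bar V_t|_0=\mathcal O(\delta^2).$$

Let $\psi$ be the flow of $\bar V_t\,dt+W(dt,\cdot)$ started at $u_n$, and let $\nu_w=\psi_w\#\mu_{u_n}$. For smooth $f$, the function $g_t=f\circ\psi_t^{-1}$ solves the transport equation [17, Section 4.4]

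$$dg=\big(\tfrac q2\Delta g-\bar V\cdot\nabla g\big)dt-\sum_je_j\cdot\nabla g\,dW^j.$$

In Itô's formula for $\int g\rho\,dx$, the stochastic integrals cancel. The bracket equals $-q\int\rho\,\Delta g\,dx\,dt$ and cancels the two Laplacians. What remains is

$$d\int g\rho\,dx=\int\nabla g\cdot(V-\bar V)\,\rho\,dx\,dt.$$

Taking the supremum over a countable dense family of smooth $1$-Lipschitz functions $f$, we obtain

$$\mathbf d(\mu_w,\nu_w)\le|\nabla\psi_w|_0\int_{u_n}^w|\nabla\psi_t^{-1}|_0\,|V_t-\bar V_t|_0\,dt=\mathcal O(\delta^2).$$

The bounds on $F_n'$, together with (2.7) and $H^m\subset C^2$, now give

$$\big|DF_n(\mu_w)[\xi_w]-DF_n(\nu_w)[\xi_w]\big|\le C\delta^{2\vartheta-2}\,|\xi_w|_{r+1}\,\mathbf d(\mu_w,\nu_w)=\mathcal O(\lambda\delta^{2\vartheta}).\tag{5.5}$$

Next, $\zeta_t=\psi_t^*\xi_t$ satisfies (4.2), by (2.2) and Lemma 2.1. By interpolation, $\|F_n\|_{C^\vartheta(\mathcal P)}\le C\delta^\vartheta$. Proposition 4.1 on $[u_n,w]$ provides $\Xi_n=\mathcal O(\lambda)$ such that

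$$\big|\mathbb E_{u_n}DF_n(\nu_w)[\xi_w]\big|\le C\delta^\vartheta\tau_n^{(\vartheta-1)/2}\,\Xi_n\le C\delta^{\vartheta/2}(w-u)^{(\vartheta-1)/2}\,\Xi_n.\tag{5.6}$$

The upper bounds in (5.5) and (5.6) do not depend on $F$, and their constants do not depend on $n$. Applying $\mathbb E_u$ and summing over $n\ge0$ completes the proof. ∎

## 6. An equation without strong solution: proof of Theorem 1.3

In this section $\sigma=0$ and $\alpha\gamma<1$. The letters $m,r,\kappa,\lambda,a,k$ receive new meanings, and $\mathbf e$ is the first coordinate vector.

The idea is to place a small cluster of atoms at each scale $r_n$. If two solutions are shifted by much more than $r_n$, the noise deforms their clusters differently. The drift reads this difference and turns it into a shift much larger than $r_{n-1}$.

### 6.1 Construction

Fix an integer $m>\gamma$, a number $\kappa\in(\alpha\gamma,1)$, and $\lambda\in(1,1/\kappa)$. Let $A=12+6\gamma$, and choose $\eta>0$ so small that

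$$\gamma-\eta>1,\qquad\kappa+A\eta\le\lambda\kappa,\qquad\lambda(\kappa+A\eta)\le1-3\eta.$$

For $n\ge n_0$, with $n_0$ large, set

$$r_n=2^{-\lambda^n},\quad\ell_n=r_n^\eta,\quad a_n=r_n^\kappa,\quad\theta_n=\ell_n^{3+2\gamma},\quad\tau_n=(\theta_n\ell_n)^2,\quad\delta_n=a_n\tau_n^{3/2}=a_n\ell_n^A.$$

The conditions on $\eta$ give

$$a_{n+1}\le\delta_n,\qquad\delta_{n+1}\ge r_n\ell_n^{-3}.\tag{6.1}$$

The constants below do not depend on $n$ or $n_0$.

**The initial law.** List the point $0$ and then the points $ir_n\mathbf e$, for $1\le i\le m$ and $n\ge n_0$, by increasing $n$. Call them $x_0,x_1,\dots$, and let $\mu_0=\sum_jw_j\delta_{x_j}$ with $w_j=2\cdot3^{-j-1}$.

The positions of the atoms can be read from the measure. Namely, if $\mu=\sum w_j\delta_{y_j}$, $\mu'=\sum w_j\delta_{y_j'}$ and $d_j=\operatorname{dist}(y_j,y_j')$, then

$$d_j\le9^{j+1}\,\mathbf d(\mu,\mu').\tag{6.2}$$

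To see this, test $\mu'-\mu$ against $\min(\operatorname{dist}(\cdot,y_j),d_j)$. Since $\sum_{i>j}w_i=w_j/2$, we get $w_jd_j/2\le\mathbf d(\mu,\mu')+\sum_{i<j}w_id_i$. By induction, $\sum_{i\le j}w_id_i\le(3^{j+1}-1)\mathbf d(\mu,\mu')$, which implies (6.2).

**The observables.** For $f:\mathbb R^d\to\mathbb R^d$, let

$$O_n(f)=r_n^{\eta-\gamma}\sum_{i=0}^m(-1)^i\binom mi\,\mathbf e\cdot f(ir_n\mathbf e).$$

This finite difference vanishes on affine maps. For periodic $f$, it satisfies

$$|O_n(f)|\le C\ell_n^{1/2}\,|f|_{\gamma-\eta/2}.\tag{6.3}$$

Let $g$ be a Lipschitz periodic function equal to $\mathbf e\cdot x$ for $|x|\le1/4$. In $O_n(\phi)$, replace $\mathbf e\cdot\phi(ir_n\mathbf e)$ by $g(\phi(ir_n\mathbf e)-\phi(0))$. By (6.2), the result is a function of $\phi\#\mu_0$ with Lipschitz constant at most $C^nr_n^{-\gamma}$. Extend it to $\mathcal P$ with the same constant, truncate it at $\pm1$, and call the result $G_n$. Then

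$$G_n(\phi\#\mu_0)=O_n(\phi)\qquad\text{if }|\nabla\phi|_0\le1/\ell_n\text{ and }|O_n(\phi)|\le1.\tag{6.4}$$

**The drift.** Given times $S_n\in[2^{-n},\frac32\,2^{-n}]$, let $J_n=[S_n,U_n]$ with $U_n=S_n+\tau_n$. For $n_0$ large, we have $U_{n+1}<2^{-n}$ and $U_{n_0}\le T$. Define

$$b(t,x,\mu)=\sum_{n\ge n_0}\mathbf 1_{J_n}(t)\,a_nG_n(\mu)\,\mathbf e.$$

The $\alpha$-Hölder constant of $a_nG_n$ is at most $2C^{n\alpha}r_n^{\kappa-\alpha\gamma}$, which is bounded in $n$. So (H) holds.

Let $b^N$ be the same sum restricted to $n\le N$, and let $\tilde b^N=b^N+a_{N+1}\mathbf 1_{J_{N+1}}\mathbf e$. Both drifts converge uniformly to $b$. Both are Lipschitz in $\mu$, so Picard iteration gives strong solutions, depending measurably on $S=(S_n)$. Let $\phi,\tilde\phi$ be their flows, driven by the same $W$. Let $k_t\mathbf e$ be the drift of $\tilde\phi$ minus that of $\phi$.

### 6.2 The cascade

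We now take the $S_n$ independent, uniformly distributed in their intervals, and $\mathcal F_0$-measurable. For $n_0\le n\le N+1$, define the event

$$E_n=\Big\{\Big|\int_{J_n}k_t\,dt\Big|\ge\tfrac12a_n\tau_n\theta_n\Big\}.$$

The event $E_{N+1}$ always occurs.

**Lemma 6.1.** *For $n_0\le n\le N$, we have $\mathbb P(E_{n+1}\setminus E_n)\le C2^n\ell_n$, with $C$ independent of $N$.*

*Proof.* **Step 1: a difference in the drifts separates the solutions.** Let $D_t=\tilde\phi_t(0)-\phi_t(0)$. It is the sum of $\mathbf e\int_0^tk_u\,du$ and of a martingale whose bracket has density at most $C|D_t|^2$.

Let $n_0\le j\le N+1$. We have $|k|\le2a_{j+1}$ before $S_j$, and $|k|\le2a_j$ on $J_j$. Conditionally on $S$, Gronwall's lemma and (6.1) give

$$\|D_{S_j}\|_{L^2}\le C\delta_j,\qquad\sup_{t\le U_j}\|D_t\|_{L^2}\le Ca_j\tau_j.$$

It follows that $\|D_{U_j}-\mathbf e\int_{J_j}k_t\,dt\|_{L^2}\le C\delta_j$. On $E_j$, the absolute value of this integral lies between $\delta_j/(2\ell_j)$ and $2a_j\tau_j$. Hence, on $E_j$ and outside an event of probability $C\ell_j^2$,

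$$\operatorname{dist}\big(\phi_{U_j}(0),\tilde\phi_{U_j}(0)\big)\ge\delta_j.\tag{6.5}$$

**Step 2: the noise separates the observables.** Let $\psi,\tilde\psi$ be the flows which agree with $\phi,\tilde\phi$ up to time $U=U_{n+1}$ and have no drift afterwards. They are independent of $S_n$, and they agree with $\phi,\tilde\phi$ up to time $S_n$. After time $U$, both are transported by the same map $\psi_t\circ\psi_U^{-1}$.

Let $\mathcal G$ be the event that (6.5) holds for $j=n+1$, and that $\psi_t$, $\tilde\psi_t$, $\psi_t\circ\psi_U^{-1}$ and their inverses are $\ell_n^{-1}$-Lipschitz for all $t\ge U$. This event is determined by $\psi$, $\tilde\psi$ and $U$. By Step 1 and Lemma 2.1, $\mathbb P(E_{n+1}\setminus\mathcal G)\le C\ell_n$.

On $\mathcal G$ and for $t\ge U$, the point $\psi_t(0)$ is at distance at least $\ell_nr_n$ from $\psi_t(ir_n\mathbf e)$ for $1\le i\le m$. By (6.1), its distance from $\tilde\psi_t(ir_n\mathbf e)$, for $0\le i\le m$, is at least

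$$\ell_n\delta_{n+1}-mr_n/\ell_n\ge\ell_nr_n.$$

The drifts are constant in space, so $Y_t=O_n(\tilde\psi_t)-O_n(\psi_t)$ is a martingale. It starts from $0$, and

$$\frac{d\langle Y\rangle_t}{dt}=\sup_{\|h\|_H\le1}\big|O_n(h\circ\tilde\psi_t)-O_n(h\circ\psi_t)\big|^2.$$

By (6.3) and Lemma 2.1, this density has bounded expectation. For a lower bound, test against $\mathbf e$ times a smooth bump of height $1$ and radius $\ell_nr_n$ centred at $\psi_t(0)$. This field has $H$-norm at most $C(\ell_nr_n)^{-\gamma}$, and it vanishes at all the other points involved. Therefore

$$\frac{d\langle Y\rangle_t}{dt}\ge C^{-1}\ell_n^{2+2\gamma}\qquad\text{on }\mathcal G,\text{ for }t\ge U.$$

By Tanaka's formula, every local time of $Y$ has expectation at most $\mathbb E|Y_T|\le C$. The occupation formula gives $\mathbb E\int_0^T\mathbf 1\{|Y_t|\le\theta_n\}\,d\langle Y\rangle_t\le C\theta_n$. Since $S_n$ is independent of $(Y,\mathcal G)$ and has density at most $2^{n+1}$,

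$$\mathbb P\big(\mathcal G,\ |Y_{S_n}|\le\theta_n\big)\le C2^n\theta_n\ell_n^{-2-2\gamma}=C2^n\ell_n.$$

**Step 3: the drift reads the difference.** Conditionally on $S$, the processes $O_n(\phi_t)$ and $O_n(\tilde\phi_t)$ are martingales whose brackets have densities of bounded expectation. By Doob's inequality, each stays on $J_n$ within $\theta_n/4$ of its value at $S_n$, outside an event of probability $C\tau_n/\theta_n^2=C\ell_n^2$. By (6.3) and Lemma 2.1, the conditions in (6.4) hold for both flows at all times, outside an event of probability $C\ell_n$.

Outside these events, if $|Y_{S_n}|>\theta_n$, then $k$ has constant sign on $J_n$ and $|k|\ge a_n\theta_n/2$ there. So $E_n$ occurs. ∎

Since $\sum_n2^n\ell_n<\infty$, we can fix $n_0$ so that

$$\mathbb P(E_{n_0})\ge\tfrac12\qquad\text{for every }N\ge n_0.\tag{6.6}$$

### 6.3 Conclusion

Fix $S$, and let $\mu^\circ$ be the solution without drift. By Girsanov's theorem, (1.1) has a weak solution, and every solution satisfies

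$$\mathbb E\,\Phi(W,\mu)=\mathbb E\Big[\mathcal E_T\Big(\int_0^\cdot\langle b(t,\mu^\circ_t),dW_t\rangle_H\Big)\,\Phi\Big(W-\int_0^\cdot b(t,\mu^\circ_t)\,dt,\ \mu^\circ\Big)\Big]$$

for all bounded measurable $\Phi$. Here $\mathcal E$ is the stochastic exponential, and $W$ is identified with the sequence $(W^j)$. This proves uniqueness in law. The same formula holds for $b^N$ and $\tilde b^N$. It shows that the corresponding pairs $(W,\mu^N)$ and $(W,\tilde\mu^N)$ converge in law to $(W,\mu)$.

Let $Q(\mu)=\int_{J_{n_0}}a_{n_0}G_{n_0}(\mu_t)\,dt$, which is a bounded continuous functional. Suppose that a strong solution exists, so that $Q(\mu)=\Psi(W)$ for a bounded measurable $\Psi$. For every bounded continuous $\Psi'$,

$$\mathbb E|Q(\mu^N)-\Psi'(W)|\longrightarrow\mathbb E|\Psi(W)-\Psi'(W)|.$$

The limit can be made arbitrarily small. Hence $Q(\mu^N)\to\Psi(W)$ in $L^1$, and the same holds for $Q(\tilde\mu^N)$. Their difference $\int_{J_{n_0}}k_t\,dt$ therefore tends to $0$ in $L^1$.

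If a strong solution existed for every $S$, dominated convergence would give $\mathbb P(E_{n_0})\to0$ as $N\to\infty$. This contradicts (6.6). So for some $S$ there is no strong solution. ∎

## Appendix A. Proofs of Lemmas 2.1, 2.2, 4.3 and 5.1

*Proof of Lemma 2.1.* This is classical [17, Section 4.6]; we recall the argument to track the constants. Write $r=l+\eta$ with $l\in\mathbb N$, and choose $\eta<\eta'<1$ with $l+\eta'<\gamma$. Then $H^s\subset C^{l+\eta'}$. By duality, $x\mapsto(e_j(x))_j$ belongs to $C^{l+\eta'}(\mathbb T^d;\ell^2)$. By [17, Theorem 4.6.5], $\phi$ is a flow of $C^l$ diffeomorphisms.

For $1\le i\le l$, the derivative $\nabla^i\phi$ solves a linear equation whose coefficients are first derivatives of the driving fields, with a source polynomial in the lower derivatives of $\phi$. The matrix $(\nabla\phi)^{-1}$ also solves a linear equation. By Cauchy–Schwarz, terms containing $\beta$ obey the same moment bounds as stochastic integrals, with constants depending only on the bound for $\int\|\beta\|_H^2\,dt$.

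Let $Y$ be one of $\phi-\mathrm{id}$, $\nabla^i\phi$ and $(\nabla\phi)^{-1}$. The Burkholder–Davis–Gundy and Gronwall inequalities give, by induction on $i$,

$$Y_t(x)-Y_u(x)=\mathcal O(|t-u|^{1/2}),\qquad(Y_t-Y_u)(x)-(Y_t-Y_u)(y)=\mathcal O(|t-u|^{1/2}|x-y|^{\eta'}).$$

Kolmogorov's criterion, first in $x$ and then in $t$, gives the bounds on $\phi$ and on $(\nabla\phi)^{-1}$. The bounds on $\phi^{-1}$ follow from $\nabla\phi^{-1}=(\nabla\phi)^{-1}\circ\phi^{-1}$. ∎

*Proof of Lemma 2.2.* (a) We use a mollification of the kind found in [5]. Let $f_n$ be the Fejér kernel. Let $\pi_n$ be a smooth probability density on the space of real mean-zero trigonometric polynomials with the same frequencies, supported in $\{|p|_0\le1\}$. Set

$$F^n(\mu)=\int F\Big(\big(1-\tfrac1n\big)f_n*\mu+\tfrac1n(1+p)\Big)\pi_n(p)\,dp.$$

The argument of $F$ is a $1$-Lipschitz function of $\mu$ for $\mathbf d$, and it converges uniformly to $\mu$. The change of variable $p\mapsto p+(n-1)(f_n*\mu-1)$ moves the dependence on $\mu$ into $\pi_n$. So $F^n$ is a smooth compactly supported function of finitely many Fourier coefficients, and is therefore regular.

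(b) Let $\mathrm{pr}$ be the nearest-point projection of $\mathbb V$ onto $\mathcal P$, which is $1$-Lipschitz. By (2.7), $F\circ\mathrm{pr}\in C^{\eta/m}(\mathbb V)$. Let $P_n$ be finite-rank orthogonal projections increasing to the identity. Take

$$F^n(x)=\int F\circ\mathrm{pr}(P_nx+y)\,\pi_n(y)\,dy,$$

where $\pi_n$ is now a smooth probability density on the range of $P_n$, supported in the ball of radius $1/n$. The convergence is uniform on $\mathcal P$ by compactness. ∎

*Proof of Lemma 4.3.* Divide $[u,t]$ into $2^n$ equal intervals $J$, and let $\Sigma_n=\sum_J\mathbb E_{\min J}\int_JY_w\,dw$. The hypothesis gives $\|\Sigma_0\|_{L^p}\le CA(t-u)^{(1+\vartheta)/2}$.

The difference $\Sigma_{n+1}-\Sigma_n$ is a sum of $2^n$ martingale differences, each of $L^p$ norm at most $CA|J|^{(1+\vartheta)/2}$. By Burkholder's inequality in Hilbert spaces,

$$\|\Sigma_{n+1}-\Sigma_n\|_{L^p}\le CA\,2^{-n\vartheta/2}(t-u)^{(1+\vartheta)/2}.$$

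Likewise, $\int_u^tY_w\,dw-\Sigma_n$ is a sum of $2^n$ martingale differences of norm at most $2|J|\sup_w\|Y_w\|_{L^p}$, so it tends to $0$. Summing over $n$ proves the lemma. ∎

*Proof of Lemma 5.1.* (a) The function $\mu\mapsto\inf_\nu\{F(\nu)+2^{n(1-\eta)}\mathbf d(\mu,\nu)\}$ is $2^{n(1-\eta)}$-Lipschitz and lies within $2^{-n\eta}$ of $F$. By Lemma 2.2(a), there is a regular $G_n$ with $\operatorname{Lip}G_n\le2^{n(1-\eta)}$ and $|G_n-F|\le2\cdot2^{-n\eta}$ on $\mathcal P$. Since $F$ is regular, we may take $G_n=F$ for all large $n$. Set $F_0=G_0$ and $F_n=G_n-G_{n-1}$.

(b) Let $h=2^{-n(2-\eta)}$ and

$$G_n(x)=\sup_z\inf_y\Big\{F(y)+\frac{\|z-y\|_{\mathbb V}^2}{2h}-\frac{\|z-x\|_{\mathbb V}^2}h\Big\}.$$

By the theorem of Lasry and Lions [19], $G_n$ is differentiable with a $(C/h)$-Lipschitz derivative. The choices $y=x$ and $z=x$ give, respectively, $G_n\le F$ and $G_n\ge F-C2^{-n\eta}$. Again we may replace $G_n$ by $F$ for all large $n$, and we define $F_n$ as in (a). The bound on $F_n'$ follows from the other two bounds, by Taylor's formula with an increment of length $2^{-n}$. ∎

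## Appendix B. The energy inequality (3.2)

This is a classical commutator computation. By density, we may assume that $y$ is smooth. Let $J=(1-\Delta)^{m/2}$, which is a differential operator because $m$ is even. Let $g=J^{-1}y$, so that $\|y\|_{\mathbb V}=\|g\|_{L^2}$.

For a vector field $h$, write $A=A_h=\operatorname{div}(h\,\cdot)$, and set

$$P=J^{-1}AJ=A+R,\qquad R=J^{-1}[A,J].$$

Both $[A,J]$ and $[A,[A,J]]$ are differential operators of order $m$. Hence $R$ and $[A,R]=J^{-1}[A,[A,J]]-R^2$ are bounded on $L^2$. Since $A+A^*=\operatorname{div}h$, the operator $S=P+P^*$ satisfies

$$\|S\|\le C\|h\|_{C^{m+3}},\qquad\|[S,P]\|\le C\|h\|_{C^{m+3}}^2.$$

Moreover,

$$2\langle Ay,y\rangle_{\mathbb V}=\langle Sg,g\rangle,\qquad2\langle A^2y,y\rangle_{\mathbb V}+2\|Ay\|_{\mathbb V}^2=\big\langle([S,P]+S^2)g,g\big\rangle.$$

Finally,

$$2\mathcal L=\sum_h\big(A_h^2+A_{(h\cdot\nabla)h}\big)-2A_\beta,\qquad\mathcal M_j=-A_{e_j},$$

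where $h$ runs over the $e_j$ and the columns of $\varsigma$. Under (H2) we have $\gamma>m+4$, so $\sum_h\|h\|_{C^{m+4}}^2$ and $\|\beta\|_{C^{m+3}}$ are bounded. Summing the above estimates gives (3.2). ∎
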